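\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}

\newcommand\mv{\mathcal{V}}
\newcommand\mz{\mathcal{Z}}
\newcommand\mn{\mathcal{N}}
\newcommand\ml{\mathcal{L}}
\newcommand\ms{\mathcal{S}}
\newcommand\mo{\mathcal{O}}
\newcommand\fm{\mathfrak{M}}
\newcommand\ft{\mathfrak{T}}
\newcommand\pone{\mathbb{P}^1}
\newcommand\tensor{\otimes}
\newcommand\ve{\varepsilon}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\Hess{\operatorname{Hess}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Conformal blocks and hyperbolic geometry]{Conformal blocks and hyperbolic geometry in higher genus}
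\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14D07, 17B68, Secondary 32G15, 81T40}

\begin{abstract}
We determine the large level limit of the Hodge metric on the vacuum line of the $(2,r)$ minimal model, whose conformal blocks are Galois conjugate to those of $\operatorname{SO}(3)$. In every genus $g\geq 2$ the vacuum spans the top Hodge bundle, its rescaled curvature tends to the Weil--Petersson form, and the normalized partition function tends to the inverse square root of the Selberg zeta function at $2$.
\end{abstract}
\maketitle

\section{Introduction}
Fix a genus $g\geq 2$ and an odd integer $r=2k+1\geq 5$. The $(2,r)$ minimal model is the simple Virasoro vertex algebra of central charge $c=13-3r-12/r$. It has an irreducible module $M_1$ of conformal weight $h=-\frac12+\frac{3}{2r}$. Placing $M_1$ at $n$ points of a curve and taking coinvariants gives a projectively flat vector bundle $\mv_n$ on $\fm_{g,n}$, dual to the bundle of conformal blocks \cite{BFMz,DGT1,DGT2}. The monodromy is a Galois conjugate of that of the $\operatorname{SO}(3)$ part of the $\mathfrak{sl}_2$ theory at level $r-2$. It is the conjugate that occurs in the volume conjecture of Chen and Yang \cite{CY}. (This identification is not used in the proofs.)

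In genus $0$, the conformal blocks of an affine Lie algebra are holomorphic forms of top degree on a smooth projective variety, by work of Ramadas \cite{R} and Belkale \cite{B}. Looijenga \cite{L} for $\mathfrak{sl}_2$, and Belkale and Mukhopadhyay \cite{BM} for classical Lie algebras and $G_2$, determined exactly which forms occur. These blocks have a single Hodge type, so their period map is constant. Their Galois conjugates behave differently. Hodge numbers of the conjugates were computed by Belkale, Fakhruddin and Mukhopadhyay \cite{BFM} and by Godfard \cite{G}. Godfard also proved that a polarized variation of Hodge structure exists in every genus, and proposed the study of its period map. For $r=5$, Deroin and March\'e \cite{DM} had found that it uniformizes five moduli spaces of dimension at most four. Our aim is to find, in all genera, the top step of the Hodge filtration and the behavior of its metric for large $r$.

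Let $\Omega_n$ be the section of $\mv_n$ given by the tensor product of the highest weight vectors. We call it the vacuum. Let $\langle\ ,\ \rangle$ be the polarization, a flat indefinite Hermitian form which we take to be positive on the top Hodge bundle. Set $P_n=\langle\Omega_n,\Omega_n\rangle$. This is the $n$-point function of the minimal model.

\begin{theorem}\label{top}
For $n=0,1,2$, the top Hodge bundle of $\mv_n$ has rank one, and $\Omega_n$ is a nowhere vanishing section of it. In particular $P_n>0$.
\end{theorem}

The function $P_0$ depends on a frame of the Hodge line bundle $\lambda$. On the Teichm\"uller space $\ft_g$ we use the wedge product $s$ of the normalized abelian differentials. Its Quillen norm is given by $\|s\|^2=\det\im\tau/\det'\Delta$, where $\tau$ is the period matrix and $\Delta$ is the Laplacian of the hyperbolic metric. The product
$$\mz_r=P_0\,\|s\|^{c}$$
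does not depend on the frame. It is a function on $\fm_g$, defined up to a constant factor: the partition function of the minimal model on hyperbolic surfaces. Let
$$\zeta_X(2)=\prod_{\gamma}\prod_{j\geq 2}\bigl(1-e^{-j\ell_\gamma(X)}\bigr)$$
be the value at $2$ of the Selberg zeta function of $X$. Here $\gamma$ runs over the oriented primitive closed geodesics, and $\ell_\gamma$ is the length.

\begin{theorem}\label{main}
There are constants $C_r>0$ such that, as $r\to\infty$,
\begin{equation}\label{limit}
\mz_r(X)=C_r\,\zeta_X(2)^{-1/2}\bigl(1+O(1/r)\bigr),
\end{equation}
uniformly with all derivatives on compact subsets of $\fm_g$. Moreover $\log(\mz_r/C_r)$ has a complete asymptotic expansion in powers of $1/r$.
\end{theorem}

Normalize the Weil--Petersson form $\omega_{WP}$ so that its class is $\pi^2\kappa_1$. The Chern form of the Quillen metric is then $\omega_{WP}/12\pi^2$ \cite{ZT}, and we obtain:

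\begin{corollary}\label{wp}
The Chern form of the top Hodge bundle of $\mv_0$ equals
$$-\frac{c}{24\pi^2}\,\omega_{WP}+\frac{i}{4\pi}\,\partial\bar\partial\log\zeta_X(2)+O(1/r).$$
After multiplication by $8\pi^2/r$ it converges to $\omega_{WP}$, smoothly on compact sets.
\end{corollary}

The proof also recovers the length spectrum: the normalized Verlinde loop operator of $\gamma$ has vacuum expectation $\pm\cosh(\ell_\gamma/2)+O(1/r)$ (Remark \ref{lengths}). The hyperbolic metric itself is recovered with an error that is the same for all curves of all genera.

\begin{theorem}\label{metric}
On every curve $X$ of genus $g\geq2$, the pseudometric $-4\,\partial_z\partial_{\bar z}\log P_1\,|dz|^2$ is bounded above by the hyperbolic metric. Its area is exactly $1-3/r$ times the hyperbolic area.
\end{theorem}

\begin{remark}
Physicists expect the $(2,r)$ minimal string to tend to Jackiw--Teitelboim gravity, whose measure on $\fm_g$ is the Weil--Petersson measure. This was proposed by Saad, Shenker and Stanford \cite{SSS}. In the explanation due to Seiberg and Stanford (see \cite{MT}), the minimal model is replaced by a formal Liouville path integral. The one loop term of such an integral is $\zeta_X(2)^{-1/2}$ \cite{TT}. Theorem \ref{main} proves this prediction for the minimal model factor of the string measure. We do not treat the other factors, the constants $C_r$, or uniformity near the boundary of $\fm_g$.
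\end{remark}

\begin{question}
Does \eqref{limit} continue analytically to $\langle\Omega_0(X),\Omega_0(Y)\rangle$ for all $X,Y\in\ft_g$? The exponential growth rate would then be given by the renormalized volume of a quasi-Fuchsian manifold, in line with \cite{CY}.
\end{question}

The proof has three steps.

\subsubsection{The first step}
We prove Theorem \ref{top} by moving one marked point on a totally degenerate curve. On each component the bundle splits into hypergeometric systems, and the vacuum is a line of the largest possible degree. This forces it into the top Hodge bundle on all nearby curves.

\subsubsection{The second step}
The form $\langle\ ,\ \rangle$ is indefinite and gives no estimates by itself. With Theorem \ref{top}, a Schwarz lemma bounds $\Omega_0$ in the Hodge norm on balls of radius $r^{-1/2}$. On these balls the loop operators are perturbations of the traces of the holonomy of a projective structure. Invariance of $\langle\ ,\ \rangle$ makes the traces real in the limit, and the structure is then Fuchsian. This gives the asymptotic expansion.

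\subsubsection{The third step}
We deduce an expansion of $P_2$, and read off the constant term of $\log\mz_r$ from the differential equation that $P_2$ satisfies.

\smallskip
The construction of loop operators from a degenerate field is due to Verlinde \cite{V}. Their formal relation to traces of holonomy is well known in Liouville theory \cite{AGGTV,DGOT}. Three analytic lemmas are postponed to Section \ref{key}. Throughout, $g$ is fixed, and constants are independent of $r$ and uniform on compact sets.

\section{Conformal blocks}
\subsection{The minimal model}
Put $t=2/r$, so that $c=13-6t-6/t$. We refer to \cite{BPZ,W} for the following facts. The irreducible modules $M_0,\dots,M_{k-1}$ are self-dual, and $M_a$ has conformal weight
$$h_a=-\frac{a(r-2-a)}{2r}.$$
These weights decrease strictly with $a$, and $h=h_1=-\frac12+\frac{3t}{4}$. The highest weight vector of $M_1$ is killed by $L_{-1}^2-tL_{-2}$.

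Call a triple of labels $(a,b,l)$ with sum $S$ \emph{admissible} if $S\geq 2k-2$, or if $S$ is even and the triangle inequalities hold. The space of three-point blocks on $\pone$ has dimension one for admissible triples, and is zero otherwise. Write $a^+=\min(a+1,k-1)$. Then $(1,a,b)$ is admissible exactly when $b=a-1$ or $b=a^+$. Note that the formula for the weights gives $h_{a^+}=h_{a+1}$ in all cases.

\subsection{Coinvariants and sewing}
For any genus and any labels $a_1,\dots,a_n$, the coinvariants form a vector bundle. It becomes flat after twisting by $\lambda^{-c/2}\tensor\bigotimes\psi_i^{-h_{a_i}}$ \cite{DGT1,DGT2}. The fractional powers introduce only roots of unity, which will play no role. After choosing a frame of $\lambda$ and coordinates at the marked points, we regard the vacuum $\Omega$ locally as a holomorphic function with values in the space of flat sections. The Virasoro operators act by differential operators. Hence the values of $\Omega$ span this space.

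Near a nodal curve with plumbing parameters $q_e$, the space of flat sections is a direct sum over the labellings $\mathbf b$ of the nodes. Each summand is a tensor product over the components $v$ of the normalization. The component of $\Omega$ in the summand $\mathbf b$ is
\begin{equation}\label{sew}
\prod_e q_e^{h_{\mathbf b(e)}}\Bigl(\bigotimes_v\Omega_v+O(q)\Bigr),
\end{equation}
where the bracket is holomorphic \cite{DGT2,Gui}. We refer to the label of a node as a channel.

\subsection{Hodge structures}
These bundles form a modular functor \cite{BFMz,DW}. Therefore the following applies.

\begin{theorem}[Godfard \cite{G}]\label{godfard}
For a suitable $N$, the flat bundles extend to the orbifold compactifications of the moduli spaces with charts $q_e=x_e^N$. They carry polarizable complex variations of Hodge structure, with rational Hodge degrees. These are compatible with the decompositions on the boundary strata, with permutations of the points, and with insertion of $M_0$. The degrees may be shifted by $\sum_i d(a_i)$, for any rational function $d$ of the labels with $d(0)=0$.
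\end{theorem}

We choose the shift so that two-point blocks on $\pone$ have degree $0$. Hodge degrees then add under sewing. Write $E^0,E^1,\dots$ for the Hodge bundles, where $E^j$ has degree $j$ less than the top degree, and put $F_j=E^0\oplus\dots\oplus E^j$. The $F_j$ are holomorphic subbundles, and differentiation carries $F_j$ into $F_{j+1}$. The induced maps $\theta:E^j\to E^{j+1}$ form the Higgs field. The Hodge metric is $(-1)^j\langle\ ,\ \rangle$ on $E^j$, and we write $\|\ \|_x$ for its norm at a point $x$. The flat connection is $D+\theta+\theta^*$, where $D$ is the Chern connection of $\bigoplus E^j$. For a holomorphic section $e$ of $E^j$ over a disc,
\begin{equation}\label{curv}
\partial_z\partial_{\bar z}\log\|e\|^2\geq\frac{\|\theta^*e\|^2-\|\theta e\|^2}{\|e\|^2}.
\end{equation}
Equality holds at points where $De=0$, and everywhere if $E^j$ has rank one.

\section{Correlation functions and projective structures}
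\subsection{The differential equation}
Choose a base point $\mathbb H/\Gamma$ of $\ft_g$, and let $m=(m_1,\dots,m_{3g-3})$ be holomorphic coordinates. The Bers family presents the curve $X_m$ as $D_m/\Gamma_m$. Here $D_m$ is a quasidisc with $0,1,\infty$ on its boundary, equal to $\mathbb H$ at the base point. Let $q_i(x)$ be the quadratic differential representing $dm_i$, normalized so that
\begin{equation}\label{pair}
\partial_\mu f=-\frac1\pi\int_{X}\mu(x)\,\bigl(q(x)\cdot\partial_mf\bigr)\,d^2x
\end{equation}
for every Beltrami differential $\mu$ and function $f$. Let $S_B$ be the Bergman projective connection, so that the normalized bidifferential is $(x-y)^{-2}+\frac16S_B(x)+\cdots$. Let
$$G(x,z)=\sum_{\gamma\in\Gamma_m}\frac{z(z-1)\,\gamma'(x)^2}{(\gamma x-z)\,\gamma x\,(\gamma x-1)}=\frac1{x-z}+\cdots$$
be the Bers kernel, and put $G'=\partial_zG$. In the frame $s$, the insertion of the stress tensor at $x$ is given by the Ward identity (\cite{EO,BS}, see also \cite{TW})
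$$T(x)\Omega_n=\Bigl(q(x)\cdot\partial_m+\frac c{12}S_B(x)+\sum_{j=1}^n\bigl(G(x,z_j)\partial_{z_j}+hG'(x,z_j)\bigr)\Bigr)\Omega_n.$$
The relation $L_{-1}^2=tL_{-2}$ becomes
\begin{equation}\label{bpz}
\partial_{z_j}^2\Omega_n=t\,\bigl[T(x)\Omega_n\bigr]_{x=z_j},
\end{equation}
where the bracket denotes the constant term of the Laurent series. Since $\langle\ ,\ \rangle$ is flat and conjugate linear in its second argument, $P_n$ satisfies \eqref{bpz} as well.

\subsection{A review of projective structures}\label{classical}
Note that $tc\to-6$. If $t\partial_m$ is replaced by a vector $p\in\mathbb C^{3g-3}$, the limit of \eqref{bpz} is
\begin{equation}\label{oper}
\psi''=Q(z;m,p)\,\psi,\qquad Q(z;m,p)=q(z)\cdot p-\tfrac12S_B(z).
\end{equation}
This is the general projective structure on $X_m$. Let $\tau_\gamma(m,p)$ be the trace of its holonomy along $\gamma\in\Gamma$; the sign is fixed by a choice of $\gamma'^{-1/2}$. Put $\Sigma=6\log\|s\|$ and $p_F=\partial_m\Sigma$. We need four classical facts.
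\begin{enumerate}
\item[(P1)] The Fuchsian structure is the one with $p=p_F(m)$. That is, $q\cdot\partial_m\log\|s\|^2=S_B/6$ in a Fuchsian coordinate \cite{ZT}.
\item[(P2)] The holonomy of \eqref{oper} is irreducible and not unitary. If all $\tau_\gamma$ are real, it therefore preserves a unique circle in $\pone$.
\item[(P3)] In that case the developing map pulls the circle back to finitely many disjoint essential simple closed curves in $X_m$. There are none exactly when $p=p_F$ \cite{F,Go}.
\item[(P4)] Near any given $m$, there are $\gamma_1,\dots,\gamma_{6g-6}$ such that $p\mapsto(\im\tau_{\gamma_j}(m,p))_j$ is a local diffeomorphism at $p_F$ (cf. \cite{F}).
\end{enumerate}
For (P4), choose traces that are local coordinates on the character variety, and use the Eichler--Shimura isomorphism $H^0(X,K^2)\simeq H^1(\Gamma,\mathfrak{sl}_2(\mathbb R))$.

\section{The first step}
\subsection{Four-point blocks}
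Let $\mv(1,a,b,l)$ be the bundle on $\overline{\fm}_{0,4}=\pone$ obtained by moving $M_1$ among three fixed points. Its rank is at most two. Put $S=a+b+l$.

\begin{lemma}\label{four}
\begin{enumerate}
\item If $S\leq 2k-2$, then $\mv(1,a,b,l)$ is unitary and has at most one Hodge type.
\item If $S\geq2k-1$, then $\mv(1,a,b,l)=E^0\oplus E^1$ with $E^0$, $E^1$ of rank one. The vacuum spans $E^0$, and $\deg E^0=-\deg E^1=(S-2k+2)/r$. At the point labelled $a$ the line $E^0$ is the channel $a^+$, and similarly for $b$ and $l$.
\end{enumerate}
\end{lemma}
\begin{proof}
The rank is two in case (2), and (1) is clear for rank less than two. So assume that the rank is two. The components of the vacuum are independent solutions of the genus $0$ form of \eqref{bpz}, which is a hypergeometric equation. Its exponent differences are $d_a,d_b,d_l$, where
$$d_a=h_{a-1}-h_{a+1}=\frac{r-2-2a}{r}\in(0,1).$$

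Suppose $S\leq2k-2$. Lowering any one label by $1$ gives an admissible triple. Hence $S$ is odd and $(a,b,l)$ satisfies the triangle inequalities. It follows that $d_a+d_b+d_l>1$ and $d_a+d_b-d_l<1$, in any order of the labels. These are the conditions for a spherical triangle with angles $\pi d_a,\pi d_b,\pi d_l$. By Schwarz the monodromy is irreducible and unitary, so there is only one Hodge type.

Suppose $S\geq2k-1$. The Wronskian has no zeros off the three points. So the line spanned by the vacuum has degree $\frac12(1-d_a-d_b-d_l)=(S-2k+2)/r>0$. Thus the bundle is not unitary, $\theta\neq0$ and $\deg E^1<0$. The line maps to zero in $E^1$ and so equals $E^0$. By \eqref{sew} it specializes to the channel of smaller weight.
\end{proof}

\subsection{Hodge degrees}
The Hodge numbers of the $\mathfrak{sl}_2$ theories are known \cite{BFM,G}. We derive directly the form that we need.

\begin{lemma}\label{degree}
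The three-point block of an admissible triple has Hodge degree
$$\varpi(a,b,l)=\max\bigl(0,\tfrac12S-k+1\bigr).$$
\end{lemma}
\begin{proof}
We have $\varpi(0,a,a)=0$ by normalization. The two Hodge degrees of $\mv(1,1,a,a)$ are $2\varpi(1,a,a-1)$ and $2\varpi(1,a,a^+)$. By Lemma \ref{four} they are equal for $1\leq a\leq k-2$, and the second is larger by $1$ for $a=k-1$. So $\varpi(1,a,a+1)=0$ and $\varpi(1,k-1,k-1)=\frac12$. This settles $l\leq1$.

Now let $l\geq2$ and $a\leq b$. Then $(a^+,b,l-1)$ is admissible. By Lemma \ref{four}, the largest Hodge degree of $\mv(1,a,b,l-1)$ is attained in the channel $l$ at the third point, and in the channel $a^+$ at the first. Therefore
$$\varpi(a,b,l)=\varpi(1,a,a^+)+\varpi(a^+,b,l-1),$$
and the formula follows by induction on $l$.
\end{proof}

Compute the Hodge degrees of $\mv_n$ at a totally degenerate curve whose marked points lie on distinct components. They are non-negative and congruent to $n/2$ modulo $\mathbb Z$. The largest is
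\begin{equation}\label{topdegree}
(g-1)(k-1)+n/2,
\end{equation}
and it is attained only when every node has label $k-1$. Hence $E^0$ has rank one.

\subsection{Proof of Theorem \ref{top}, Part I}
We show that $\Omega_n$ lies in $F_0$ for $n=1,2$. Choose a totally degenerate curve $C_0\in\overline{\fm}_{g,n-1}$ whose components $B_v$ are smooth. Smooth it with parameters $q_e=(c_ex)^N$, where $c_e\neq0$. The remaining marked point moves on an orbifold surface over the $x$-disc, with local equation $x'x''=c_ex$ at the nodes. The surface is smooth and the fiber $x=0$ is reduced.

The restriction of $\mv_n$ to $B_v$ is a direct sum over the labellings $\mathbf b$ of the nodes of $C_0$ that are admissible on the other components. Up to a shift of degrees, the summand is $\mv(1,a,b,l)$, where $a,b,l$ are the labels on $B_v$. Say that $\mathbf b$ is \emph{maximal at $v$} if every node on $B_v$ has label $k-1$. This holds exactly when $S$ takes its largest value, which is at least $2k-1$. In that case let $\mn_{v,\mathbf b}$ be the top Hodge line of the summand.

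By \eqref{sew} and Lemma \ref{four}, the section $\Omega_n$, divided by its leading powers, spans a line subbundle $\mn$ near $C_0$. We have $\mn|_{B_v}=\mn_{v,\mathbf b_0}$, where $\mathbf b_0$ is maximal everywhere. Let $j$ be minimal with $\mn\subseteq F_j$. Divide the non-zero map $\mn\to F_j/F_{j-1}$ by the largest possible power of $x$, and restrict to $C_0$. We get a non-zero map $\sigma:\mn|_{C_0}\to E^j|_{C_0}$.

By Lemma \ref{four}, the lines $\mn_{v,\mathbf b}$ have the same degree as $\mn|_{B_v}$. All other Hodge bundles of the summands are semistable of smaller slope. So $\sigma|_{B_v}$ has components only in the lines $\mn_{v,\mathbf b}$. Each component $\sigma_{v,\mathbf b}$ is either zero or nowhere zero.

Suppose $\sigma_{v,\mathbf b}\neq0$, and let $e$ be a node joining $B_v$ to $B_{v'}$. When the moving point reaches $e$, a new component replaces $e$ by two nodes. The line $\mn_{v,\mathbf b}$ specializes to the labelling with $k-1$ at both of these, and $\mathbf b$ at the other nodes. Seen from $B_{v'}$, this labelling lies in the summand $\mathbf b$. Hence $\mathbf b$ is maximal at $v'$ and $\sigma_{v',\mathbf b}\neq0$. Since $C_0$ is connected, $\mathbf b=\mathbf b_0$. The lines $\mn_{v,\mathbf b_0}$ have the degree \eqref{topdegree}, so $j=0$. As the $c_e$ vary these families fill an open set. Thus $\Omega_n\in F_0$ everywhere.

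\subsection{Proof of Theorem \ref{top}, Part II}
We show that $\Omega_n$ has no zeros for $n=1,2$. We have seen that it has none on the compact fibers near $C_0$. The number of zeros on a fiber is the degree of a line bundle, unless the section vanishes on the whole fiber. So the zero divisor is a union of fibers of $\fm_{g,n}\to\fm_{g,n-1}$.

At a general point of this divisor write $\Omega_n=f^\nu\Omega'$. Here $\nu\geq1$, $\Omega'\neq0$, and $f$ is a function on the base with $df\neq0$. Substitute this in the equation \eqref{bpz} for the moving point $z$. Modulo $f^\nu$ we find
$$q(z)\cdot\partial_mf+G(z,w)\,\partial_wf=0\quad\text{along } f=0,$$
where $w$ is the other marked point, and the second term is absent if $n=1$. This is impossible, because the $q_i$ and $G(\cdot,w)$ are linearly independent.

\subsection{Proof of Theorem \ref{top}, Part III}
We turn to $n=0$. Let $V$ be the space of flat sections of $\mv_2$ near the diagonal. It splits as $V=V'\oplus V''$, according to the channels $0$ and $1^+$. The summand $V'$ is the space of flat sections of $\mv_0$. Put the two points at $o\pm y/2$. Then \eqref{sew} reads
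\begin{equation}\label{ope}
\Omega_2=y^{\alpha}A(y^2)+y^{\beta}B(y^2),\qquad \alpha=1-\tfrac32t,\quad\beta=\tfrac12t.
\end{equation}
Here $A$ and $B$ are holomorphic with values in $V'$ and $V''$, and $A(0)=\Omega_0$. Only even powers of $y$ occur, because the rotation by $\pi$ about $o$ exchanges the points and preserves each line of three-point blocks.

The section $y\partial_y(y^{-\beta}\Omega_2)$ lies in $F_1$, and its leading term is $(\alpha-\beta)y^{\alpha-\beta}\Omega_0$. So $\Omega_0$ lies in $F_1(\mv_2)$ on the boundary. By \eqref{topdegree} it lies in $F_0(\mv_0)$.

Thus $\prod q_e^{-h'}\Omega_0$, with $h'=h_{k-1}=-k(k-1)/2r$, is a section of a line bundle on the compactification of $\fm_g$. The one-dimensional strata span the numerical classes of curves in $\overline{\fm}_g$ (see \cite{GKM}). So it suffices to show that this section has no zeros on them. Its zero divisor is then effective and numerically trivial, hence empty. By \eqref{sew} there are no zeros on the zero-dimensional strata. Two vacua remain to be checked, and we use the Wronskian argument of \cite{MMS}. Note that $h_{k-1-j}=h'+j(j+1)/2r$.

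The first is the vacuum on $\fm_{0,4}$ with all labels $k-1$. Its $k$ components have exponents $h_a-2h'$ at $0$ and $1$, and $h_a$ at $\infty$, for $0\leq a\leq k-1$. The orders of their Wronskian at the three points add up to
$$3\sum_ah_a-4kh'-\binom k2=\frac{(k-1)k(k+1)+k^2(k-1)}{2r}-\binom k2=0.$$
So the Wronskian has no other zeros.

The second is the vacuum on $\fm_{1,1}$ with label $k-1$. It is a vector valued modular form of weight $h'+c/2$. It has $\nu=\lfloor(k+1)/2\rfloor$ components, with exponents $h_{k-1-j}$ for $0\leq j<\nu$. By the valence formula, the Wronskian has no zeros in the upper half plane provided that
$$\sum_{j<\nu}h_{k-1-j}=\frac{\nu(\nu-1+h'+c/2)}{12}.$$
Since $h_{k-1-j}-\frac c{24}=\frac{(2j+1)^2}{8r}-\frac1{24}$, this reduces to $(2\nu-1)(2k-2\nu)=k(k-1)$. That identity holds for both $2\nu=k$ and $2\nu=k+1$. Theorem \ref{top} is proved. \qed

\begin{remark}\label{boundary}
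Let $n\leq2$. By \eqref{sew}, $\Omega_n$ divided by its leading powers does not vanish identically on any boundary divisor. So it spans $F_0$ on the whole compactification. The leading exponents are $h_{k-1}$ or $h_2$, and in particular are $O(r)$. For $n=0$ the class of $F_0$ is
$$\frac{k(k-1)}{2r}\Bigl(\bigl(12-\tfrac2k\bigr)\lambda-[\partial\overline{\fm}_g]\Bigr).$$
This is asymptotic to $r\kappa_1/8$, in agreement with Corollary \ref{wp}. Positivity of the determinants of these bundles of conformal blocks is studied in \cite{Ch}.
\end{remark}

\begin{remark}\label{unique}
The variation $\mv_n$ is a direct sum of irreducible ones, and the line $F_0$ lies in one of them. Since the values of $\Omega_n$ span, $\mv_n$ is irreducible. So its flat Hermitian form is unique up to a scalar. The spaces $V'$ and $V''$ are orthogonal, because $\alpha-\beta\notin\mathbb Z$. We scale the form on $V$ so that it restricts on $V'$ to minus the form of $\mv_0$.
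\end{remark}

\subsection{Proof of Theorem \ref{metric}}
Restrict $\mv_1$ to $X$. By \eqref{curv},
$$\varrho:=-\partial_z\partial_{\bar z}\log P_1=\|\theta\Omega_1\|^2/\|\Omega_1\|^2.$$
The right side of \eqref{bpz} is of first order, so it lies in $F_1$. Hence $\theta^2\Omega_1=0$ in the direction of $X$. Applying \eqref{curv} to $\theta\Omega_1$ gives $\partial_z\partial_{\bar z}\log\varrho\geq2\varrho$ wherever $\varrho\neq0$. So $4\varrho|dz|^2$ has curvature at most $-1$, and the Ahlfors--Schwarz lemma gives the bound. The function $P_1$ defines a metric on $K_X^{-h}$. The area is therefore $-4\pi h(2g-2)=(1-3/r)\,2\pi(2g-2)$. \qed

\section{Bounds for the vacuum}
\begin{proposition}\label{apriori}
Let $n=0$ or $2$. Let $K$ be a compact set of values of the coordinates $m$, or $(m,z,w)$.
\begin{enumerate}
\item The gradient of $t\log P_n$ is bounded in the H\"older space $C^{1/2}$ near $K$.
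\item For each $R$ there is a constant $C$ such that, for large $r$,
$$\|\Omega_n(x)\|_{x_0}^2\leq CP_n(x)\quad\text{if } x_0\in K,\ |x-x_0|\leq R\sqrt t.$$
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{topdegree}, $E^j=0$ for $j>gk$. Apply Lemma \ref{schwarz} to coordinate discs of a fixed size. For unit vectors near $K$ we get
\begin{equation}\label{higgs}
\|\theta:E^{j-1}\to E^j\|^2\leq Cj/t.
\end{equation}

For $j=1$ this says that the complex Hessian of $-t\log P_n$ lies between $0$ and $C$. By Remark \ref{boundary}, $-t\log P_n$ is the weight of a continuous semipositive metric on a $\mathbb Q$-line bundle over $\overline{\fm}_{g,n}$. This bundle is a combination of $\lambda$, the $\psi_i$ and the boundary divisors, with bounded coefficients. Fix smooth metrics on these bundles and subtract their weights. We obtain functions $\phi_r$ on the compact orbifold with $i\partial\bar\partial\phi_r\geq-\omega$, for a fixed K\"ahler form $\omega$. Such functions are bounded in $L^1$ once their suprema are normalized to be $0$. Their Laplacians are bounded near $K$, so interior elliptic estimates give (1).

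For (2), transport $\Omega_n(x)\in E^0$ along the segment from $x$ to $x_0$, parametrized by $[0,1]$. In a $D$-parallel frame the equation is $\dot v=-(\theta+\theta^*)v$. By \eqref{higgs}, this operator has norm at most $C\sqrt j$ on $F_{j-1}$, and it maps $F_{j-1}$ to $F_j$. So the $j$-th term of the Picard series has norm at most $C^j\sqrt{j!}/j!$ times $P_n(x)^{1/2}$. The sum converges.
\end{proof}

\section{Loop operators}
\subsection{Rescaling}
From now on $m_0$ varies in a small closed ball of $\ft_g$, and $p$ in a compact set. Given $\delta,\eta$ with $\delta\eta=t$ and a holomorphic function $\Phi$ of $m$, put
$$\widehat\Phi(\xi)=e^{-p\cdot\xi/\eta}\,\Phi(m_0+\delta\xi).$$
This replaces $m$ by $m_0+\delta\xi$, and $t\partial_m$ by $p+\eta\partial_\xi$. The rescaled equations \eqref{bpz} make sense for all small complex $\delta$ and $\eta$, and depend holomorphically on them. Let $\mo_R$ be the Banach space of bounded holomorphic functions on the polydisc $|\xi_i|<R$.

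\begin{definition}
A family of operators on functions of $\xi$, depending on $(\delta,\eta)$ and continuously on $(m_0,p)$, is \emph{regular} if the following hold.
\begin{enumerate}
\item There is a $\nu$ such that, for each $R$, it is a holomorphic family of bounded operators $\mo_{R+\nu}\to\mo_R$ for $(\delta,\eta)$ near $0$.
\item Its Taylor coefficients in $(\delta,\eta)$ are differential operators with polynomial coefficients.
\item It is invariant under $(\delta,\eta,\xi)\mapsto(-\delta,-\eta,-\xi)$.
\end{enumerate}
\end{definition}
Products of regular operators are regular. They act with the same norm on functions with values in any finite dimensional normed space, as one sees by applying linear forms.

\subsection{Monodromy}
Choose $o\in D_{m_0}$ and a small $y_0>0$, and let $(z_*,w_*)=(o+y_0/2,o-y_0/2)$. Let $Y(m)$ be the value at $(z_*,w_*)$ of
$$(\Omega_2,\ \partial_z\Omega_2,\ \partial_w\Omega_2,\ \partial_z\partial_w\Omega_2).$$
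For $\gamma\in\Gamma$, choose a branch of $\log\gamma'$ and a path from $z_*$ to $\gamma z_*$ that avoids $\Gamma w_*$. Continuation along the path gives
\begin{equation}\label{monodromy}
\gamma'(z)^h\,\Omega_2(\gamma z,w)=U_\gamma\Omega_2(z,w),
\end{equation}
where $U_\gamma$ is an isometry of $V$. We suppress the choices from the notation. Products and inverses of such operators are of the same kind, and we arrange that $U_{\gamma^{-1}}=U_\gamma^{-1}$. Let $\Pi:V\to V'$ be the orthogonal projection. The \emph{loop operator} is $W_\gamma=\Pi U_\gamma|_{V'}$. Clearly
\begin{equation}\label{adjoint}
\langle W_\gamma v,v'\rangle=\langle v,W_{\gamma^{-1}}v'\rangle,\qquad v,v'\in V'.
\end{equation}

\begin{proposition}\label{loop}
There are regular operators $\ms_\gamma$ (a row of length four) and $\ml_\gamma$ with
$$U_\gamma\widehat\Omega_0=\ms_\gamma\widehat Y,\qquad W_\gamma\widehat\Omega_0=\ml_\gamma\widehat\Omega_0.$$
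At $\delta=\eta=0$ the $\ms_\gamma$ are linear forms on $\mathbb C^4$, and these forms span the dual space. Moreover
\begin{equation}\label{symbol}
2\ml_\gamma=\tau_\gamma+\delta\,\partial_m\tau_\gamma\cdot\xi+\eta\,\partial_p\tau_\gamma\cdot\partial_\xi+O(|\delta|^2+|\eta|^2),
\end{equation}
where $\tau_\gamma$ and its derivatives are evaluated at $(m_0,p)$.
\end{proposition}
\begin{proof}
For a multivalued function $\Phi(y)$ of the configuration $o\pm y/2$, define
$$I(\Phi)=\frac1{2\pi}\int_0^{2\pi}\frac{\Phi(e^{i\pi}y)-e^{i\pi\beta}\Phi(y)}{(e^{i\pi\alpha}-e^{i\pi\beta})\,y^\alpha}\,d\vartheta,\qquad y=y_0e^{i\vartheta}.$$
This is holomorphic in $t$ near $0$, where $e^{i\pi\alpha}-e^{i\pi\beta}=-2$. By \eqref{ope}, $I(\Omega_2)=\Omega_0$. So $U_\gamma\Omega_0$ is obtained by applying $I$ to the left side of \eqref{monodromy}. By Lemma \ref{transport}, the values needed are obtained from $\widehat Y$ by regular operators. This defines $\ms_\gamma$. By Lemma \ref{frobenius}, $\Pi\widehat Y=\mathcal F\widehat\Omega_0$ for a regular $\mathcal F$. Put $\ml_\gamma=\ms_\gamma\mathcal F$.

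Now let $\delta=\eta=0$. The equations reduce to \eqref{oper} in $z$ and in $w$. Their solutions form the tensor square of the solution space of \eqref{oper}. The form $I$ is a non-zero antisymmetric form on this space, and $\ms_\gamma$ is its composite with the holonomy in the first factor. By (P2) the holonomy matrices span all $2\times2$ matrices. So the $\ms_\gamma$ span.

Let $\Psi$ be a pair of solutions of \eqref{oper} with Wronskian $1$, and let $H$ be its holonomy matrix along $\gamma$. The operator $\mathcal F$ produces the solution $\det(\Psi(w),\Psi(z))$. Its continuation along $\gamma$ is $\det(\Psi(w),H\Psi(z))$. We have
$$\det(\Psi(w),H\Psi(z))-\det(\Psi(z),H\Psi(w))=\operatorname{tr}H\cdot\det(\Psi(w),\Psi(z)).$$
Hence $2\ml_\gamma=\tau_\gamma$ at $\delta=\eta=0$. The same computation applies whenever $\delta\eta=0$. For $\eta=0$ it shows that $2\ml_\gamma$ is multiplication by $\tau_\gamma(m_0+\delta\xi,p)$. For $\delta=0$ it shows that $2\ml_\gamma$ multiplies $e^{\kappa\cdot\xi}$ by $\tau_\gamma(m_0,p+\eta\kappa)$. This gives \eqref{symbol}.
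\end{proof}

\section{The second step}
\subsection{The limiting projective structure}
Put $p_r=t\,\partial_m\log P_0$.

\begin{proposition}\label{fuchsian}
We have $p_r=p_F+O(t^{2/3})$.
\end{proposition}
\begin{proof}
Rescale with $p=p_r(m_0)$ and $(\delta,\eta)=(t^{2/3},t^{1/3})$. Let $v=P_0(m_0)^{-1/2}\widehat\Omega_0$. By Proposition \ref{apriori}(1), $p$ is bounded, and for bounded $\xi$ we have
$$t\log P_0(m_0+\delta\xi)-t\log P_0(m_0)-2\delta\re(p\cdot\xi)=O(\delta^{3/2})=O(t).$$
By Proposition \ref{apriori}(2), $\|v\|_{m_0}$ is therefore bounded on each polydisc. Also $\langle v,v\rangle=1$ and $\langle\partial_\xi v,v\rangle=0$ at $\xi=0$. So \eqref{symbol} gives $2\langle W_\gamma v(0),v(0)\rangle=\tau_\gamma+O(t^{2/3})$. Since $\tau_{\gamma^{-1}}=\tau_\gamma$, it follows from \eqref{adjoint} that
\begin{equation}\label{real}
\im\tau_\gamma(m,p_r(m))=O(t^{2/3}).
\end{equation}

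By Proposition \ref{apriori}(1), every sequence of the $p_r$ has a subsequence converging locally uniformly on $\ft_g$. Let $p_\infty$ be such a limit. The form $p_\infty-p_F$ is the limit of $t\,\partial_m\log\mz_r$, so it is invariant under the mapping class group. By \eqref{real}, $p_\infty$ is a continuous family of projective structures with real traces. The multicurve of (P3) is the inverse image of a circle under a local diffeomorphism, so it moves by an isotopy as $m$ varies. Its isotopy class is thus fixed by every mapping class. It must be empty, and $p_\infty=p_F$. Hence $p_r\to p_F$, and the rate follows from \eqref{real} and (P4).
\end{proof}

\subsection{The asymptotic expansion}\label{expansion}
Now rescale with $p=p_F(m_0)$ and $\delta=\eta=\ve:=\sqrt t$. Again let $v=P_0(m_0)^{-1/2}\widehat\Omega_0$. By Proposition \ref{fuchsian}, $p_r-p=O(\ve)$ within distance $O(\ve)$ of $m_0$. So $\|v\|_{m_0}$ is bounded on each polydisc, by Proposition \ref{apriori}(2). The holomorphic function
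$$f(\xi,\xi')=\langle v(\xi),v(\bar\xi')\rangle$$
is then bounded on each polydisc, and $f(0,0)=1$. Let $\Sigma_2(\xi,\bar\xi)$ be the quadratic term of the Taylor series of $\Sigma$ at $m_0$.

\begin{proposition}\label{gauss}
There are entire functions $f_j$, independent of $r$ and continuous in $m_0$, such that $f=\sum_{j<J}\ve^jf_j+O(\ve^J)$ on each polydisc, for each $J$. We have $f_0=e^{\Sigma_2}$, and $f_j$ has the parity of $j$.
\end{proposition}
\begin{proof}
By \eqref{adjoint}, $f$ is killed by $\ml_\gamma\tensor1-1\tensor\overline{\ml}_{\gamma^{-1}}$. The term of order zero in $\ve$ cancels, since $\tau_\gamma$ is now real. By \eqref{symbol},
\begin{equation}\label{firstorder}
\bigl(\partial_p\tau_\gamma\cdot\partial_\xi-\overline{\partial_p\tau_\gamma}\cdot\partial_{\xi'}+\partial_m\tau_\gamma\cdot\xi-\overline{\partial_m\tau_\gamma}\cdot\xi'\bigr)f=\ve\,\mathcal R_\gamma(\ve)f.
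\end{equation}
Here $\mathcal R_\gamma(\ve)$ is a holomorphic family of operators with a fixed loss of radius. Differentiating the identity $\im\tau_\gamma(m,\partial_m\Sigma)=0$ shows that the operator on the left kills $e^{\Sigma_2}$. By (P4), the vectors $(\partial_p\tau_{\gamma_j},-\overline{\partial_p\tau_{\gamma_j}})$ form a basis of $\mathbb C^{6g-6}$. So \eqref{firstorder} can be solved for the gradient of $e^{-\Sigma_2}f$. Integrating along rays from the origin gives
$$f=e^{\Sigma_2}+\ve\,\mathcal R(\ve)f,$$
with $\mathcal R$ of the same kind as $\mathcal R_\gamma$. Iterate this $J$ times, starting from a large polydisc on which $f$ is bounded. This gives the expansion. The parity follows because $\ve\mathcal R(\ve)$ is invariant under $(\ve,\xi,\xi')\mapsto(-\ve,-\xi,-\xi')$.
\end{proof}

By definition,
$$\log P_0(m_0+\ve\xi)=\log P_0(m_0)+2\ve^{-1}\re(p_F(m_0)\cdot\xi)+\log f(\xi,\bar\xi).$$
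So each derivative of $\log P_0$ of positive order has a locally uniform asymptotic expansion in integral powers of $t$, with finitely many negative powers. The same is then true of $\log\mz_r=\log P_0+c\Sigma/6$. For the first derivatives we get $\partial_m\log P_0=p_F/t+O(1)$. Since $c/6=-1/t+O(1)$, the expansion of $d\log\mz_r$ has no negative powers. The coefficients in the expansions of the higher derivatives are the distributional derivatives of these coefficients. So they have no negative powers either. Therefore, for suitable constants $C_r$,
\begin{equation}\label{series}
\log(\mz_r/C_r)\sim\Lambda_0+t\Lambda_1+t^2\Lambda_2+\cdots
\end{equation}
with all derivatives, where the $\Lambda_j$ are smooth real functions. It remains to find $\Lambda_0$.

\begin{remark}\label{lengths}
Proposition \ref{gauss} and \eqref{symbol} also give
$$\frac{\langle W_\gamma\Omega_0,\Omega_0\rangle}{P_0}=\tfrac12\tau_\gamma(m,p_F)+O(t)=\pm\cosh(\ell_\gamma/2)+O(1/r).$$
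\end{remark}

\section{The third step}
\subsection{The two-point function}
Let $\rho(z)|dz|^2$ be the hyperbolic metric of $D_m$, and put $u=P_2/P_0$.

\begin{proposition}\label{twopoint}
Locally uniformly off the diagonal,
$$u=C\rho(z)^h\rho(w)^h\bigl(1+t\varphi(m,z,w)+O(t^2)\bigr).$$
Here $C\neq0$ is a constant, and $\varphi$ is a real function of two distinct points of $X_m$. The expansion may be differentiated once in $m$ or $w$, and twice in $z$.
\end{proposition}
\begin{proof}
We first express $\Omega_2$ through the translates of $\Omega_0$. By Proposition \ref{loop} and compactness, we can choose finitely many $\gamma$ so that the matrix $\ms$ with rows $\ms_\gamma$ has a left inverse $\mathcal K$ at $\delta=\eta=0$. We can take $\mathcal K$ continuous in $(m_0,p)$. The regular operator $\mathcal E=1-\mathcal K\ms$ vanishes at $\delta=\eta=0$, and
$$\widehat Y=\sum_{j<J}\mathcal E^j\mathcal K\,\widehat\Xi+\mathcal E^J\widehat Y,\qquad \Xi=(U_\gamma\Omega_0)_\gamma.$$
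Truncating the Taylor series and using $\widehat\Xi=\ms\widehat Y$, we get
\begin{equation}\label{parametrix}
\widehat Y=\mathcal P_J\widehat\Xi+O\bigl((|\delta|+|\eta|)^J\sup\|\widehat Y\|\bigr).
\end{equation}
Here $\mathcal P_J$ is a differential operator, polynomial in $\xi,\delta,\eta$. The supremum is over a larger polydisc, and the norm is the Hodge norm at $x_0=(m_0,z_*,w_*)$.

The pairings $\langle U_\gamma\Omega_0(m),U_{\gamma'}\Omega_0(m')\rangle$ are matrix coefficients of loop operators. In the scaling of Section \ref{expansion} they are of the form $-P_0(m_0)\ml_{\gamma''}f$. So they have complete expansions in $\ve$. In particular, each of their derivatives at $(m_0,m_0)$ is bounded by a power of $r$ times $P_0(m_0)$.

We use \eqref{parametrix} twice. First take $p=t\,\partial_m\log P_2(x_0)$ and $(\delta,\eta)=(t^{2/3},t^{1/3})$. As in the proof of Proposition \ref{fuchsian}, we have $\|\widehat\Omega_2\|^2\leq CP_2(x_0)$ for bounded $\xi$ and for $(z,w)$ within $t$ of $(z_*,w_*)$. Cauchy's estimate gives $\|\widehat Y\|^2\leq Ct^{-4}P_2(x_0)$. Take $J=15$, and pair the first entry of \eqref{parametrix} with itself at $\xi=0$. We get $P_2(x_0)\leq Cr^{\nu}P_0(m_0)+CtP_2(x_0)$ for some fixed $\nu$. Hence, for large $r$,
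$$P_2(x_0)\leq Cr^{\nu}P_0(m_0).$$

Next take the scaling of Section \ref{expansion}. By the last inequality and Proposition \ref{apriori}, $\|\widehat Y\|^2/P_0(m_0)$ is bounded on each polydisc by a constant times a fixed power of $r$. Since $J$ is arbitrary, the error in \eqref{parametrix} is negligible to all orders. By Lemma \ref{transport}, we conclude that
$$\langle\widehat\Omega_2(\xi,z,w),\widehat\Omega_2(\bar\xi',z',w')\rangle/P_0(m_0)$$
has a complete expansion in $\ve$, with the parity property of Proposition \ref{gauss}. Its derivatives in $z$ and $w$ do too, by \eqref{bpz}. The leading term is $f_0$ times a Hermitian form $\mathfrak h$, evaluated on $\Psi(z)\tensor\Psi(w)$ and $\Psi(z')\tensor\Psi(w')$. Here $\Psi$ is a pair of solutions of the Fuchsian equation \eqref{oper}, with Wronskian $1$ and real holonomy.

Divide by $f$ and restrict to $\xi'=\bar\xi$, $z'=z$, $w'=w$. The result is $u(m_0+\ve\xi,z,w)$, and its leading term is independent of $\xi$. So $u$ and $\partial_mu$ have expansions in non-negative integral powers of $t$.

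The quotient $u/\rho(z)^h\rho(w)^h$ is single valued on $X_m\times X_m$. So $\mathfrak h$ is invariant under the holonomy in each factor. By (P2) it is a multiple of the tensor square of the form $i\det(a,\bar b)$. Applying $I$ in both arguments must give $-f_0$, by Remark \ref{unique}. This fixes the multiple as a non-zero number independent of $m_0$. Finally, $|\det(\Psi(z),\overline{\Psi(z)})|=2\rho(z)^{-1/2}$, which gives the stated form of $u$.
\end{proof}

\subsection{The variation of the hyperbolic metric}
We may choose the base point of the Bers family freely. So we now work at a point $X=\mathbb H/\Gamma$ where $D_m=\mathbb H$. Put
$$\Theta(x,z)=q(x)\cdot\partial_m\log\rho(z)+G(x,z)\,\partial_z\log\rho(z)+G'(x,z).$$
Recall that $\mu$ is called harmonic if $\rho\bar\mu$ is holomorphic.

\begin{lemma}\label{theta}
We have
$$\Theta(x,z)=\sum_{\gamma\in\Gamma}\frac{(z-\bar z)^2\,\gamma'(x)^2}{(\gamma x-z)^2(\gamma x-\bar z)^2}.$$
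\end{lemma}
\begin{proof}
Both sides are meromorphic quadratic differentials in $x$ with the same polar part. So it is enough to show that both have principal value integral zero against every harmonic $\mu$.

Let $\dot w(z)=-\frac1\pi\int_X\mu(x)G(x,z)\,d^2x$ be the infinitesimal quasiconformal map. By \eqref{pair}, the left side gives $-\pi(\partial_\mu\log\rho+\dot w\,\partial_z\log\rho+\partial_z\dot w)$. The bracket is the logarithmic first variation of the hyperbolic area element, and it vanishes by Ahlfors' lemma \cite{A}. For the right side, unfold and pass to the unit disc centered at $z$. We get the integral of $(1-|x|^2)^2x^{-2}$ against an antiholomorphic function. This vanishes on each circle $|x|=\text{const}$.
\end{proof}

Consequently $[\Theta(x,z)]_{x=z}=3(z-\bar z)^{-2}+\Theta^*(z)$, where $\Theta^*(z)$ is the sum of the terms with $\gamma\neq1$ at $x=z$.

\subsection{Proof of Theorem \ref{main}}
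Divide the equation \eqref{bpz} for $P_2=uP_0$ by $P_2$. By (P1),
$$q\cdot\partial_m\log P_0+\frac c{12}S_B=q\cdot\partial_m\log\mz_r$$
at the base point. So \eqref{series} and Proposition \ref{twopoint} give
$$\frac{\partial_z^2u}{u}=t\Bigl(q(z)\cdot\partial_m\Lambda_0-\tfrac12[\Theta(x,z)]_{x=z}-\tfrac12\Theta(z,w)\Bigr)+O(t^2).$$
Let $\Hess\phi=\rho\,\partial_z(\rho^{-1}\partial_z\phi)=(\im z)^{-1}\partial_z^2(\phi\im z)$ be the $(2,0)$ part of the Hessian. By Proposition \ref{twopoint}, the left side is $t\bigl(\Hess\varphi-\frac32(z-\bar z)^{-2}\bigr)+O(t^2)$. Hence
\begin{equation}\label{oneloop}
\Hess\varphi=q(z)\cdot\partial_m\Lambda_0-\tfrac12\Theta^*(z)-\tfrac12\Theta(z,w).
\end{equation}

The term $\Theta(\cdot,w)$ is the Hessian of a real function on $X-\{w\}$. Indeed, in the disc centered at $w$, a function $\chi(|x|^2)$ has Hessian $x^{-2}$ if $((1-\sigma)^2\chi'(\sigma))'=(1-\sigma)^2/\sigma^2$. There is a solution with $\chi=O((1-\sigma)^2)$, and its sum over $\Gamma$ converges. So, for each $w$, there is a real function $\phi_w$ on $X-\{w\}$ with
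$$\Hess\phi_w=q\cdot\partial_m\Lambda_0-\tfrac12\Theta^*.$$
It is smooth by elliptic regularity. For $w'\neq w$, the real function $(\phi_w-\phi_{w'})\im z$ is killed by $\partial_z^2$ and $\partial_{\bar z}^2$, so it is a polynomial. Therefore $\phi_w$ extends smoothly across $w$. Integration by parts gives $\int_X\mu\Hess\phi_w\,d^2z=0$ for harmonic $\mu$. By \eqref{pair},
\begin{equation}\label{variation}
\partial_\mu\Lambda_0=-\frac1{2\pi}\int_X\mu\,\Theta^*\,d^2z.
\end{equation}

We evaluate this by Selberg's method. Group the terms of $\Theta^*$ into conjugacy classes, and unfold. Conjugate $\gamma$ to $z\mapsto z/\mathsf q$, with $\mathsf q=e^{-\ell_\gamma}$. Let $\ell$ be the length of the primitive element of which $\gamma$ is a positive power. The class of $\gamma$ contributes
$$\frac{\mathsf q^2}{(1-\mathsf q)^2}\int_{1<|z|<e^\ell}\mu(z)\,\frac{(z-\bar z)^2}{z^2(z-\mathsf q\bar z)^2}\,d^2z.$$
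Only the dilation invariant part $\mu_0(\im z)^2/\bar z^2$ of $\mu$ matters. The contribution is thus
$$\frac{\mu_0\ell\,\mathsf q^2}{(1-\mathsf q)^2}\int_0^\pi\frac{-4\sin^4\vartheta\,d\vartheta}{(e^{i\vartheta}-\mathsf qe^{-i\vartheta})^2}=\frac{\pi\mu_0\ell}{2}\cdot\frac{\mathsf q^2(2-\mathsf q)}{(1-\mathsf q)^2}=\frac{\pi\mu_0\ell}2\sum_{j\geq2}j\,\mathsf q^j.$$
By Gardiner's formula \cite{Ga}, $\partial_\mu\ell=\frac1\pi\int_{1<|z|<e^\ell}\mu z^{-2}d^2z=\mu_0\ell/2$. Summing over all classes, we find
$$\int_X\mu\,\Theta^*\,d^2z=\pi\sum_{\gamma\text{ primitive}}\partial_\mu\ell_\gamma\sum_{j\geq2}\frac{j\,e^{-j\ell_\gamma}}{1-e^{-j\ell_\gamma}}=\pi\,\partial_\mu\log\zeta_X(2).$$
By \eqref{variation}, the real function $\Lambda_0+\frac12\log\zeta_X(2)$ is constant. With \eqref{series}, this proves Theorem \ref{main}. \qed

\section{Key lemmas}\label{key}
\subsection{A Schwarz lemma}
The next lemma compares a variation of Hodge structure with a symmetric power of the uniformizing one. Comparisons of this kind are familiar for Higgs bundles (see for instance \cite{DL}). What matters here is that the bound does not depend on the rank.

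\begin{lemma}\label{schwarz}
Let $E^0\oplus\dots\oplus E^\nu$ be a polarized variation of Hodge structure on a neighborhood of the closed unit disc. Let $b_j$ be the square of the operator norm of $\theta(\partial_z):E^{j-1}\to E^j$. Then $b_j\leq j(\nu+1-j)(1-|z|^2)^{-2}$.
\end{lemma}
\begin{proof}
Put $w_j=j(\nu+1-j)$ and $\varrho=(1-|z|^2)^{-2}$, and set $b_0=b_{\nu+1}=0$. Let $C$ be the maximum of $b_j/w_j\varrho$ over $1\leq j\leq\nu$ and the disc. We may assume that $C>0$. It is attained for some $j$ at an interior point $z_0$.

Choose unit vectors $e\in E^{j-1}$ and $e'\in E^j$ at $z_0$ with $\theta e=\sqrt{b_j}\,e'$ and $\theta^*e'=\sqrt{b_j}\,e$. Extend $e$, and the linear form $\phi$ dual to $e'$, to holomorphic sections with covariant derivative zero at $z_0$. The function
$$\chi=\log|\phi(\theta e)|^2-\log\|e\|^2-\log\|\phi\|^2$$
is at most $\log b_j$, with equality at $z_0$. So $\chi-\log\varrho$ has a local maximum there. By \eqref{curv}, at $z_0$,
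$$2\varrho\geq\partial_z\partial_{\bar z}\chi\geq2b_j-b_{j-1}-b_{j+1}\geq C\varrho\,(2w_j-w_{j-1}-w_{j+1})=2C\varrho.$$
Hence $C\leq1$.
\end{proof}

\subsection{Solving the differential equations}
The last two lemmas are instances of the Cauchy--Kovalevskaya method. They concern holomorphic solutions $\Phi(m,z,w)$ of the two equations \eqref{bpz} with $n=2$. Write $Y_\Phi=(\Phi,\partial_z\Phi,\partial_w\Phi,\partial_z\partial_w\Phi)$.

\begin{lemma}\label{transport}
Fix a path of pairs $(z,w)$ in $D_{m_0}$ with $z\notin\Gamma_{m_0}w$. The value of $\widehat Y_\Phi$ at its end is obtained from the value at its start by a matrix of regular operators, independent of $\Phi$. This holds uniformly for compact families of paths. The final value of $z$ may also depend holomorphically on $m$.
\end{lemma}
\begin{proof}
Equation \eqref{bpz} expresses $\partial_z^2\Phi$ and $\partial_w^2\Phi$ through $Y_\Phi$ and $t\partial_m\Phi$. Differentiating once, we express $\partial_z^2\partial_w\Phi$ and $\partial_z\partial_w^2\Phi$ through $Y_\Phi$ and $t\partial_mY_\Phi$. So along the path, parametrized by $\sigma\in[0,1]$,
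$$\frac{d}{d\sigma}\widehat Y_\Phi=(A+\eta B\cdot\partial_\xi)\widehat Y_\Phi.$$
The matrices $A$ and $B$ are bounded, and holomorphic in $m_0+\delta\xi$, $p$ and $t=\delta\eta$.

Consider a product of $j$ of these operators, and let each factor shrink the radius by $1/j$. By Cauchy's estimate, the product has norm at most $(C+C|\eta|j)^j$ from $\mo_{R+1}$ to $\mo_R$. The $j$-th term of the Picard series is bounded by this number divided by $j!$. So the series converges for small $\eta$. The same bound shows that the remainder tends to zero for any given solution.

Properties (2) and (3) of regular operators hold because the parameters enter only through $\delta\xi$, $\eta\partial_\xi$ and $\delta\eta$. Finally, appending a short segment in the variable $z$ gives a result that is holomorphic in the end point. We may substitute for this end point any holomorphic function of $m_0+\delta\xi$.
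\end{proof}

\begin{lemma}\label{frobenius}
Let $y_0$ be small enough. There is a column $\mathcal F$ of regular operators with the following property. Suppose that $\Phi=(z-w)^\alpha A$, with $A$ holomorphic across the diagonal and equal there to a function $A_0(m)$. Then $\widehat Y_\Phi(z_*,w_*)=\mathcal F\widehat A_0$. At $\delta=\eta=0$, the column $\mathcal F$ gives the solution of \eqref{oper} in $z$ with value $0$ and derivative $1$ at $z=w$.
\end{lemma}
\begin{proof}
Use the variables $y=z-w$ and $w$. Since $G(z,w)=y^{-1}+\cdots$, the most singular part of the equation in $z$ is $\partial_y^2+ty^{-1}\partial_y-thy^{-2}$. Its exponents are $\alpha$ and $\beta$. The rescaled equation takes the form
$$y\,\partial_y^2\widehat A+(2-2t)\,\partial_y\widehat A=\mathcal D\widehat A.$$
Here $\mathcal D$ is a combination of $1$, $\eta\partial_\xi$, $\partial_w$ and $y\partial_y$. Its coefficients are holomorphic and bounded for $|y|\leq\kappa$ and $|w-o|\leq\kappa$, for some fixed $\kappa>0$. Write $\widehat A=\sum_j\widehat A_jy^j$. Then $j(j+1-2t)\widehat A_j$ is the coefficient of $y^{j-1}$ in $\mathcal D\widehat A$. This determines $\widehat A_j$ from the earlier coefficients.

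For $\frac12\leq\sigma<1$, let $|\ |_\sigma$ be the supremum over $|\xi_i|<R+\sigma$, $|w-o|<\sigma\kappa$. Suppose that $\widehat A_0$ has norm $1$ in $\mo_{R+1}$. We claim that $|\widehat A_j|_\sigma\leq C_1^j(1-\sigma)^{-j}$ for a large constant $C_1$. Assume this for $i<j$. Cauchy's estimate, with a loss of $(1-\sigma)/(i+1)$ in $\sigma$, bounds the first derivatives of $\widehat A_i$ by $C(i+1)C_1^i(1-\sigma)^{-i-1}$. Hence
$$j^2|\widehat A_j|_\sigma\leq C\sum_{i<j}\kappa^{i+1-j}(i+1)C_1^i(1-\sigma)^{-i-1}\leq2Cj\,C_1^{j-1}(1-\sigma)^{-j},$$
if $C_1\geq2/\kappa$. The claim follows when also $C_1\geq2C$.

So the series converges for $|y|<1/2C_1$ and $|w-o|<\kappa/2$, uniformly for small $(\delta,\eta)$. As in Lemma \ref{transport}, it defines regular operators. At $\delta=\eta=0$ we have $\alpha=1$ and the equation is \eqref{oper}, which gives the last assertion.
\end{proof}

\end{document}
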